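\documentclass[12pt,english]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp Wehrl-type inequalities]{Sharp Wehrl-type inequalities on the complex ball and on Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32A36; Secondary 32A35, 81R30, 22E46, 39B62}

\keywords{Contractive inequality; Bergman space; Hardy space; Wehrl entropy; coherent state; Grassmannian}

\begin{abstract}
We prove that the critical embeddings between Hardy and weighted Bergman
spaces on the unit ball of $\mathbb C^n$ are contractions in every dimension:
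\[
\|f\|_{A^q_\beta}\le \|f\|_{A^p_\alpha},
\qquad 0<p<q<\infty,\quad n\le\alpha<\beta,\quad \frac\alpha p=\frac\beta q .
\]
We determine all cases of equality. For $p=2$, the inequality extends to all
$\alpha>0$ with $\beta\ge n$. As a consequence, we obtain the sharp lower bound
for the Wehrl entropy of the scalar holomorphic discrete series of $SU(n,1)$.
The proof uses no isoperimetric inequality.

In the compact setting, we prove the Lieb--Solovej conjecture for all complex
Grassmannians. In every representation of $SU(n)$ with a rectangular Young
diagram, coherent states maximize the integral of every continuous convex
function of the Husimi density.
\end{abstract}

\maketitle

\section{Introduction}

Wehrl-type inequalities state that, among all normalized vectors of a space of
holomorphic functions or sections, the reproducing kernels are the most
concentrated. The model case is the Fock space, where Lieb \cite{Lieb} proved
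Wehrl's conjecture that coherent states minimize the classical entropy. Lieb and
Solovej obtained the corresponding result, for all convex functionals, for
$SU(2)$ \cite{LS14} and for the symmetric representations of $SU(n)$
\cite{LS16}.

In the unit disc, the same question asks whether certain embeddings between
Hardy and Bergman spaces have norm one. It was studied in
\cite{BBHOP,BOSZ,LS21} and was settled by Kulikov \cite{Kulikov}. His proof,
like the proof of the Faber--Krahn inequality by Nicola and Tilli \cite{NT},
applies the isoperimetric inequality to superlevel sets; see also \cite{Frank}.
This is an obstacle in higher dimensions, where it requires the solution of the
isoperimetric problem in a curved K\"ahler manifold.

Even integer exponents are much easier, because one can pass to a power of the
function and use an $L^2$ estimate on a higher level. This mechanism gives the
inequalities of Burbea \cite{Burbea}, Sugita \cite{Sugita}, and van
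Haastrecht--Zhang \cite{vHZ}. It is also the basis of the recent work of Kosov
\cite{Kosov}, which was our starting point. There, dimension-free
Markov--Bernstein inequalities in $L^{2k}$ are obtained by applying an $L^2$
estimate to $k$-fold products and summing over the coordinates.

The purpose of this paper is to carry this mechanism beyond even exponents in
two settings. On the ball, we perform an $L^2$ computation for the non-integer
power $f^{q/2}$, in a form that involves only its modulus. On Grassmannians, we
use only integer powers, but we compute the deficit exactly, and the resulting
formula extends to all convex functions.

\subsection{Hardy and Bergman spaces on the ball}

Let $\mathbb B$ be the unit ball of $\mathbb C^n$ and let $V$ be its normalized
volume. For $\alpha>n$, consider the probability measure
\[
d\mu_\alpha:=c_\alpha(1-|z|^2)^{\alpha-n-1}\,dV,
\qquad
c_\alpha:=\frac{(\alpha-1)\cdots(\alpha-n)}{n!},
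\]
and let $\mu_n$ be the normalized surface measure on $\partial\mathbb B$. For
$\alpha\ge n$ and $0<p<\infty$, the space $A^p_\alpha$ consists of the
holomorphic functions on $\mathbb B$ with
\[
\|f\|_{p,\alpha}^p:=\sup_{0<t<1}\int|f(tz)|^p\,\mu_\alpha(dz)<\infty .
\]
Thus $A^p_n$ is the Hardy space $H^p$. The following statement is the
several-variable form of the conjectures considered in \cite{BBHOP,BOSZ,LS21}.

\begin{conjecture}\label{conj}
Let $0<p<q<\infty$ and $n\le\alpha<\beta$ satisfy $\alpha/p=\beta/q$. Then
\[
\|f\|_{q,\beta}\le\|f\|_{p,\alpha}\quad\forall f\in A^p_\alpha .
\]
\end{conjecture}

For $n=1$, this is Kulikov's theorem. For $n\ge2$, the case where $p=2$ and $q$
is an even integer follows from the product inequalities of \cite{Burbea}; see
also \cite{vHZ}. Li and Su \cite{LiSu} extended Kulikov's method to the ball
under an isoperimetric assumption on the complex hyperbolic space. We do not know
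of an earlier unconditional proof.

For $p=2$, the scale of spaces continues below the Hardy space. If
$f=\sum_{\mathbf m}a_{\mathbf m}z^{\mathbf m}$, then
\begin{equation}\label{eq-hilbert}
\|f\|_{2,\alpha}^2=\sum_{\mathbf m}\frac{\mathbf m!}{(\alpha)_{|\mathbf m|}}\,|a_{\mathbf m}|^2 .
\end{equation}
For $0<\alpha<n$, we take \eqref{eq-hilbert} as the definition of $A^2_\alpha$.
For all $\alpha>0$, this is the Hilbert space with reproducing kernel
$(1-\langle z,w\rangle)^{-\alpha}$. For example, $A^2_1$ is the Drury--Arveson
space.

\begin{definition}
A pair $(p,\alpha)$ is \emph{admissible} if either $0<p<\infty$ and
$\alpha\ge n$, or $p=2$ and $\alpha>0$.
\end{definition}

Our first theorem proves Conjecture~\ref{conj} and extends it to this larger
range.

\begin{theorem}\label{th-1}
Let $n\in\mathbb N$ and let $(p,\alpha)$ be admissible. Let $p<q<\infty$ and
assume that $\beta:=q\alpha/p\ge n$. Then
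\[
\|f\|_{q,\beta}\le\|f\|_{p,\alpha}\quad\forall f\in A^p_\alpha .
\]
Equality holds if and only if $f(z)=c\,(1-\langle z,a\rangle)^{-2\alpha/p}$ for
some $c\in\mathbb C$ and $a\in\mathbb B$.
\end{theorem}

The proof compares two estimates for the second moment of an extremal function.
Suppose for simplicity that $\alpha>n$. Let $\nu_p$ and $\nu_q$ be the
probability measures proportional to $|f|^p\mu_\alpha$ and $|f|^q\mu_\beta$.
After a M\"obius transformation, $\nu_q$ has barycenter zero. Testing
extremality against the products $e^{\zeta z_j}f$ and summing over $j$ gives
\[
q\int|z|^2\,d\nu_q\le p\int|z|^2\,d\nu_p .
\]
This step follows the method of Hersch \cite{Hersch} and Frank--Lieb \cite{FL}.
The new step is the reverse inequality. We express both moments through the
norms of the dilations of $f$, see Lemma~\ref{lem-2-5}, and test extremality a
second time against these dilations. The reverse inequality turns out to be
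strict unless $f$ is constant.

Taking one of the two spaces to be a Hardy space and the other a Hilbert space,
we immediately obtain sharp inequalities of Hardy--Littlewood type.

\begin{corollary}\label{cor-1}
Let $f=\sum_{\mathbf m}a_{\mathbf m}z^{\mathbf m}$ be holomorphic on
$\mathbb B$. If $0<p\le2$, then
\[
\sum_{\mathbf m}\frac{\mathbf m!}{(2n/p)_{|\mathbf m|}}\,|a_{\mathbf m}|^2\le\|f\|_{H^p}^2 .
\]
If $2\le p<\infty$, then the reverse inequality holds.
\end{corollary}

For $n=1$, these two inequalities were conjectured in \cite{BOSZ} and proved by
Kulikov \cite{Kulikov} and Llinares \cite{Llinares}, respectively.

Next, let $\alpha>n$, so that $A^2_\alpha$ carries a scalar holomorphic discrete
series representation of the universal cover of $SU(n,1)$. Let $k_z$ be the
normalized reproducing kernel at $z$, and let
$d\tau:=(1-|z|^2)^{-n-1}dV$ be the invariant measure. A \emph{state} is a
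positive operator of trace one.

\begin{corollary}\label{cor-2}
Let $\alpha>n$, let $\rho$ be a state on $A^2_\alpha$, and set
$u(z):=\langle\rho k_z,k_z\rangle$. Then
\[
-c_\alpha\int_{\mathbb B}u\log u\,d\tau\ge\sum_{j=1}^n\frac{\alpha}{\alpha-j}.
\]
Equality holds when $\rho$ is the projection onto one of the vectors $k_a$.
\end{corollary}

\subsection{Grassmannians}

Let $1\le k\le n$ and $N\in\mathbb N$. Let $\mathrm{Gr}(k,n)$ be the manifold of
$k$-dimensional subspaces of $\mathbb C^n$, with its invariant probability
measure $dW$. If $w_1,\ldots,w_k$ is an orthonormal basis of $W$, the
\emph{coherent vector}
\[
e_W:=(w_1\wedge\cdots\wedge w_k)^{\otimes N}
\]
is defined up to a phase. Let $\mathcal V=\mathcal V(\mathbb C^n)$ be the span of
all coherent vectors. This is the irreducible representation of $SU(n)$ whose
Young diagram is a $k\times N$ rectangle. For $N=1$, it is the space of $k$
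fermions, and the coherent vectors are the Slater determinants.

For a state $\rho$ on $\mathcal V$, the Husimi density is
$u_\rho(W):=\langle\rho e_W,e_W\rangle$. We fix $W_0\in\mathrm{Gr}(k,n)$ and write
$u_0(W):=|\langle e_{W_0},e_W\rangle|^2$.

The Lieb--Solovej conjecture asserts that, in every irreducible representation,
coherent states maximize the integral of every convex function of the Husimi
density. The theorem of \cite{LS16} covers projective spaces, that is, the case
$k=1$. For general compact groups, integer powers were treated in \cite{Sugita}.
We also recall a recent preprint of H.~Zhang that treats the entropy and the
power functions on compact semisimple groups by a second variation argument. We
have not been able to consult it, and we claim no novelty for those functionals.
Our second theorem covers all convex functions on all Grassmannians.

\begin{theorem}\label{th-2}
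Let $1\le k\le n$ and $N\in\mathbb N$. For every state $\rho$ on $\mathcal V$ and
every continuous convex function $\Phi\colon[0,1]\to\mathbb R$, one has
\[
\int_{\mathrm{Gr}(k,n)}\Phi(u_\rho)\,dW\le\int_{\mathrm{Gr}(k,n)}\Phi(u_0)\,dW .
\]
If $\Phi$ is strictly convex, then equality holds only when $\rho$ is the
projection onto a coherent vector.
\end{theorem}

The proof is by induction on $n$, through restriction to a random hyperplane. The
squared norm $h$ of the restriction belongs to a one-parameter family that solves
a linear differential equation depending on $N$. We insert the power $h^r$ into
the equation of level $rN$. The error has a definite sign, and its dependence on
$r$ allows us to replace $y^r$ by any convex polynomial, see
\eqref{eq-deficit}.

Unlike an estimate for power functions, Theorem~\ref{th-2} gives a sharp
inequality of Faber--Krahn type.

\begin{corollary}\label{cor-3}
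Let $0<\lambda<1$ and $E^*:=\{u_0>\lambda\}$. If $E\subset\mathrm{Gr}(k,n)$ has
the same measure as $E^*$, then, for every state $\rho$,
\[
\int_Eu_\rho\,dW\le\int_{E^*}u_0\,dW .
\]
\end{corollary}

\begin{remark}
On the ball, we treat the power functions and the entropy, but not arbitrary
convex functions. In the compact case, we do not treat non-rectangular Young
diagrams.
\end{remark}

\subsection{Notation}

Inner products are linear in the first argument. We write
$(a)_j:=a(a+1)\cdots(a+j-1)$ and $y_+:=\max\{y,0\}$. For a multi-index
$\mathbf m$, we set $|\mathbf m|:=m_1+\ldots+m_n$ and
$\mathbf m!:=m_1!\cdots m_n!$. A function in $H^p$ is identified with its
boundary values, so that $\|f\|_{p,\alpha}^p=\int|f|^p\,d\mu_\alpha$ for all
$\alpha\ge n$. For vectors $z,w$, the symbol $zw^*$ denotes the operator
$x\mapsto\langle x,w\rangle z$.

\section{The complex ball}

Throughout this section, $(p,\alpha)$ is admissible, $q>p$, and
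\[
r:=\frac qp>1,\qquad \beta:=r\alpha\ge n,\qquad s:=\frac\alpha p=\frac\beta q .
\]
A nonzero function $f\in A^p_\alpha$ is called \emph{extremal} if the embedding
$A^p_\alpha\subset A^q_\beta$ is bounded and $f$ maximizes the ratio
$\|f\|_{q,\beta}/\|f\|_{p,\alpha}$.

\subsection{M\"obius invariance}

We recall some standard facts, see \cite{Zhu}. For $a\in\mathbb B$, let $P_a$ be
the orthogonal projection onto $\mathbb Ca$. The map
\[
\varphi_a(z):=\frac{a-P_az-\sqrt{1-|a|^2}\,(z-P_az)}{1-\langle z,a\rangle}
\]
is an involutive automorphism of $\mathbb B$ that preserves $\tau$, and
\begin{equation}\label{eq-mobius}
1-\langle\varphi_a(z),\varphi_a(w)\rangle
=\frac{(1-|a|^2)(1-\langle z,w\rangle)}{(1-\langle z,a\rangle)(1-\langle a,w\rangle)} .
\end{equation}
Define
\[
U_af(z):=\frac{(1-|a|^2)^s}{(1-\langle z,a\rangle)^{2s}}\,f(\varphi_a(z)).
\]
Then $U_a^2=I$, and $U_a$ is an isometry of both $A^p_\alpha$ and $A^q_\beta$.
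For the Hardy and Bergman spaces, this is a change of variables, which also shows
that $|U_af|^q\mu_\beta$ is the image of $|f|^q\mu_\beta$ under $\varphi_a$. For
the spaces \eqref{eq-hilbert}, it follows from the transformation rule
\eqref{eq-mobius} for the reproducing kernel.

Set $v_f(z):=|f(z)|(1-|z|^2)^s$. Since $|f(0)|\le\|f\|_{p,\alpha}$, we have
\begin{equation}\label{eq-point}
v_f(a)=|U_af(0)|\le\|f\|_{p,\alpha}\quad\forall a\in\mathbb B .
\end{equation}
If $\beta>n$, then $\|f\|_{q,\beta}^q=c_\beta\int v_f^q\,d\tau$.

\subsection{Preliminary lemmas}

\begin{lemma}\label{lem-2-1}
Assume that $\beta>n$, and that $\alpha>n$ or $p=2$. Then the embedding
$A^p_\alpha\subset A^q_\beta$ is bounded.
\end{lemma}

\begin{proof}
If $\alpha>n$, then \eqref{eq-point} gives
\[
\int v_f^q\,d\tau\le\|f\|_{p,\alpha}^{q-p}\int v_f^p\,d\tau
=c_\alpha^{-1}\|f\|_{p,\alpha}^q .
\]

Let now $p=2$. It is enough to deduce the assertion for $(\alpha,\beta)$ from the
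assertion for $(\alpha+2,\beta+q)$, since finitely many such steps lead to the
case just treated. Let $Rf:=\sum_jz_j\partial_jf$. By \eqref{eq-hilbert},
\[
\|Rf\|_{2,\alpha+2}^2\le\alpha(\alpha+1)\|f\|_{2,\alpha}^2 .
\]
Hence $f\in A^2_\alpha$ implies $Rf\in A^q_{\beta+q}$. For $\beta>n$, a
holomorphic function $f$ belongs to $A^q_\beta$ if and only if $Rf$ belongs to
$A^q_{\beta+q}$, see \cite[Theorem~2.16]{Zhu}. Thus
$A^2_\alpha\subset A^q_\beta$, and the inclusion is bounded by the closed graph
theorem.
\end{proof}

\begin{lemma}\label{lem-2-2}
Under the assumptions of Lemma~\ref{lem-2-1}, an extremal function exists.
\end{lemma}

\begin{proof}
Let $C\ge1$ be the norm of the embedding. Choose $f_j$ with
$\|f_j\|_{p,\alpha}=1$ and $\|f_j\|_{q,\beta}\to C$. Fix $q_0\in(p,q)$ with
$q_0s>n$. By Lemma~\ref{lem-2-1}, the integrals $\int v_{f_j}^{q_0}\,d\tau$ are
bounded. Since
\[
\int v_{f_j}^q\,d\tau\le\bigl(\sup v_{f_j}\bigr)^{q-q_0}\int v_{f_j}^{q_0}\,d\tau,
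\]
there are $\delta>0$ and points $a_j$ such that $v_{f_j}(a_j)\ge\delta$ for all
large $j$. Replacing $f_j$ by $U_{a_j}f_j$, we may assume that
$|f_j(0)|\ge\delta$. By \eqref{eq-point} and Montel's theorem, we may also assume
that $f_j\to f$ locally uniformly. Then $x:=\|f\|_{p,\alpha}^p\in(0,1]$.

We use the Brezis--Lieb lemma \cite{BL}: if $0<p<\infty$ and a bounded sequence
$g_j$ in $L^p$ converges to $g$ almost everywhere, then
$\|g_j\|_p^p-\|g_j-g\|_p^p\to\|g\|_p^p$. It gives
\[
\|f_j-f\|_{q,\beta}^q\to C^q-\|f\|_{q,\beta}^q,
\qquad
\|f_j-f\|_{p,\alpha}^p\to1-x .
\]
When $p=2$ and $\alpha\le n$, the second limit follows instead from the weak
convergence of $f_j$ to $f$ in $A^2_\alpha$. Therefore,
\[
C^q\le\|f\|_{q,\beta}^q+C^q(1-x)^r\le C^q\bigl(x^r+(1-x)^r\bigr).
\]
Since $r>1$ and $x>0$, this forces $x=1$ and $\|f\|_{q,\beta}=C$.
\end{proof}

The next lemma is a version of Hersch's centering argument \cite{Hersch}.

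\begin{lemma}\label{lem-2-3}
Let $\nu$ be a probability measure on $\overline{\mathbb B}$ without atoms. Then
there is $a\in\mathbb B$ such that $\int\varphi_a\,d\nu=0$.
\end{lemma}

\begin{proof}
Consider the smooth function
\[
J(a):=\int\log\frac{|1-\langle z,a\rangle|^2}{1-|a|^2}\,\nu(dz),
\qquad a\in\mathbb B .
\]
We have $|z-a|^2\le2|1-\langle z,a\rangle|$ on $\overline{\mathbb B}$. Since $\nu$
has no atoms, there is $\delta\in(0,1)$ such that
\[
\nu\{z\colon|1-\langle z,a\rangle|<\delta\}\le\frac14\quad\forall a\in\mathbb B .
\]
Using the bound $|1-\langle z,a\rangle|\ge1-|a|$ on this set, we get
\[
J(a)\ge2\log\delta+\frac12\log(1-|a|)-\log(1-|a|^2).
\]
The right-hand side tends to $+\infty$ as $|a|\to1$. Hence $J$ attains its minimum
at some $a\in\mathbb B$. Differentiation with respect to $\bar a$ gives
\[
\int\frac{z}{1-\langle z,a\rangle}\,\nu(dz)=\frac{a}{1-|a|^2}.
\]
Taking the inner product with $a$ and adding $1$, we also obtain
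\[
\int\frac{\nu(dz)}{1-\langle z,a\rangle}=\frac{1}{1-|a|^2}.
\]
Substituting these identities into the definition of $\varphi_a$ and using
$P_aa=a$, we get $\int\varphi_a\,d\nu=0$.
\end{proof}

\subsection{Key lemmas}

For a nonzero $f\in A^p_\alpha$ and $0<t\le1$, set
\[
f_t(z):=f(\sqrt t\,z),\qquad
G_{p,\alpha}(t):=\frac{\|f_t\|_{p,\alpha}^p}{\|f\|_{p,\alpha}^p},\qquad
I_{p,\alpha}:=\int_0^1t^{\alpha-1}G_{p,\alpha}(t)\,dt .
\]

\begin{lemma}\label{lem-2-4}
For every $r\ge1$ and $t\in(0,1]$, one has
\[
G_{p,\alpha}(t)^r\le G_{p,\alpha}(t^r).
\]
Moreover, $\alpha I_{p,\alpha}\le1$, with equality only if $f$ is constant.
\end{lemma}

\begin{proof}
Write $G:=G_{p,\alpha}$. This function is continuous and nondecreasing, and
$G(1)=1$. We claim that $g(y):=\log G(e^{-y})$ is convex on $[0,\infty)$. For
$p=2$, this holds because $G$ is a power series with nonnegative coefficients.
For $\alpha\ge n$, it is Hardy's convexity theorem: the function
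\[
\zeta\mapsto\log\int|f(\zeta z)|^p\,\mu_\alpha(dz)
\]
is radial and subharmonic in the unit disc, since integrals of logarithmically
subharmonic functions are logarithmically subharmonic. As $g(0)=0$, convexity
gives $rg(y)\le g(ry)$. This is the first assertion.

Since $G\le1$, we have $\alpha I_{p,\alpha}\le1$, and equality implies
$G\equiv1$. In that case, letting $t\to0$ shows that $f(0)\ne0$. Thus a branch
$f^{p/2}=\sum b_{\mathbf m}z^{\mathbf m}$ is holomorphic near the origin. For
small $t$,
\[
\|f_t\|_{p,\alpha}^p
=\sum_{\mathbf m}t^{|\mathbf m|}\frac{\mathbf m!}{(\alpha)_{|\mathbf m|}}\,|b_{\mathbf m}|^2 .
\]
This expression is independent of $t$ only if $f$ is constant.
\end{proof}

\begin{lemma}\label{lem-2-5}
Let $f\in A^p_\alpha$ be nonzero. Then
\[
\sum_{j=1}^n\partial_\zeta\partial_{\bar\zeta}
\log\|e^{\zeta z_j}f\|_{p,\alpha}\Big|_{\zeta=0}
=\frac p4\Bigl(1-(\alpha-n)I_{p,\alpha}-|b|^2\Bigr)
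\]
for some $b\in\mathbb C^n$. If $\alpha\ge n$, then $b$ is the barycenter of the
probability measure proportional to $|f|^p\mu_\alpha$.
\end{lemma}

\begin{proof}
We may assume that $\|f\|_{p,\alpha}=1$.

First let $p=2$. By \eqref{eq-hilbert},
\[
\sum_{j=1}^n\|z_jz^{\mathbf m}\|_{2,\alpha}^2
=\frac{|\mathbf m|+n}{|\mathbf m|+\alpha}\|z^{\mathbf m}\|_{2,\alpha}^2
=\Bigl(1-(\alpha-n)\int_0^1t^{\alpha-1+|\mathbf m|}\,dt\Bigr)\|z^{\mathbf m}\|_{2,\alpha}^2 .
\]
By orthogonality, multiplication by $z_j$ is bounded and
\[
\sum_{j=1}^n\|z_jf\|_{2,\alpha}^2=1-(\alpha-n)I_{2,\alpha}.
\]
Since
\[
\partial_\zeta\partial_{\bar\zeta}\log\|e^{\zeta z_j}f\|_{2,\alpha}^2\Big|_{\zeta=0}
=\|z_jf\|_{2,\alpha}^2-|\langle z_jf,f\rangle|^2,
\]
the assertion holds with $b_j:=\langle z_jf,f\rangle$.

Now let $p$ be arbitrary and $\alpha\ge n$. We repeat this computation with
$|f|^{p/2}$ in place of $|f|$. For $\nu:=|f|^p\mu_\alpha$, we have
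\[
\|e^{\zeta z_j}f\|_{p,\alpha}^p=\int e^{\frac p2(\zeta z_j+\bar\zeta\bar z_j)}\,d\nu .
\]
Hence the left-hand side in the lemma equals
\[
\frac p4\Bigl(\int|z|^2\,d\nu-\Bigl|\int z\,d\nu\Bigr|^2\Bigr),
\]
and it remains to check that
\begin{equation}\label{eq-moment}
\int(1-|z|^2)\,d\nu=(\alpha-n)I_{p,\alpha}.
\end{equation}
For $\alpha=n$, both sides vanish. For $\alpha>n$, the substitution
$w=\sqrt t\,z$ gives
\[
t^{\alpha-1}G_{p,\alpha}(t)
=c_\alpha\int_{|w|^2<t}|f(w)|^p(t-|w|^2)^{\alpha-n-1}\,dV(w).
\]
Integrating over $t\in(0,1)$ and applying Tonelli's theorem, we obtain
\eqref{eq-moment}.
\end{proof}

\begin{lemma}\label{lem-2-6}
Every extremal function has the form $c\,U_a1$, with $c\ne0$ and
$a\in\mathbb B$.
\end{lemma}

\begin{proof}
Let $f$ be extremal. By Lemma~\ref{lem-2-3}, there is $a\in\mathbb B$ such that
the measure $|U_af|^q\mu_\beta$ has barycenter zero. The function $U_af$ is again
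extremal. Since $U_a^2=I$, it is enough to prove that an extremal function $f$
with
\[
\int z\,|f|^q\,d\mu_\beta=0
\]
is constant.

For each $j$, the smooth function
\[
\zeta\mapsto\log\|e^{\zeta z_j}f\|_{q,\beta}-\log\|e^{\zeta z_j}f\|_{p,\alpha}
\]
has a maximum at $\zeta=0$, so its Laplacian at this point is nonpositive. We sum
over $j$ and apply Lemma~\ref{lem-2-5} to the pairs $(q,\beta)$ and $(p,\alpha)$.
The vector $b$ vanishes for the first pair, and the term $-|b|^2$ can be dropped
for the second. This gives
\begin{equation}\label{eq-first}
r\bigl(1-(\beta-n)I_{q,\beta}\bigr)\le1-(\alpha-n)I_{p,\alpha}.
\end{equation}

Next, we compare $f$ with its dilations. By extremality,
\[
\frac{\|f_t\|_{q,\beta}}{\|f\|_{q,\beta}}\le\frac{\|f_t\|_{p,\alpha}}{\|f\|_{p,\alpha}} .
\]
Raising this to the power $q$ and using Lemma~\ref{lem-2-4}, we get
\[
G_{q,\beta}(t)\le G_{p,\alpha}(t)^r\le G_{p,\alpha}(t^r).
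\]
Since $\beta=r\alpha$, it follows that
\begin{equation}\label{eq-second}
I_{q,\beta}\le\int_0^1t^{r\alpha-1}G_{p,\alpha}(t^r)\,dt=\frac1rI_{p,\alpha}.
\end{equation}

As $\beta-n\ge0$, we may substitute \eqref{eq-second} into \eqref{eq-first}. We
obtain
\[
r-(r\alpha-n)I_{p,\alpha}\le1-(\alpha-n)I_{p,\alpha},
\]
that is,
\[
(r-1)(1-\alpha I_{p,\alpha})\le0 .
\]
By Lemma~\ref{lem-2-4}, the function $f$ is constant.
\end{proof}

\subsection{Proof of Theorem~\ref{th-1}}

First assume that $\beta>n$, and that $\alpha>n$ or $p=2$. By
Lemmas~\ref{lem-2-2} and~\ref{lem-2-6}, the norm of the embedding is attained at
some function $U_a1$. Both norms of this function are equal to $1$, which proves
the inequality.

Two endpoint cases remain. Let $\alpha=n$ and $f\in H^p$. For $\alpha'>n$, the
case already proved and the monotonicity of spherical means give
\[
\|f\|_{q,r\alpha'}\le\|f\|_{p,\alpha'}\le\|f\|_{p,n}.
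\]
Letting $\alpha'\downarrow n$ and applying Fatou's lemma, we get
$\|f\|_{q,\beta}\le\|f\|_{p,n}$.

Let $\beta=n$, so that $p=2$ and $\alpha<n$. For $0<t<1$ and $q'>q$, we have
\[
\|f_t\|_{q',\,q'\alpha/2}\le\|f_t\|_{2,\alpha}\le\|f\|_{2,\alpha}.
\]
The function $f_t$ is continuous on $\overline{\mathbb B}$, and
$\mu_{q'\alpha/2}$ converges weakly to $\mu_n$ as $q'\downarrow q$. Hence
$\|f_t\|_{q,n}\le\|f\|_{2,\alpha}$, and we take the supremum over $t$.

Thus the embedding has norm $1$ in all cases. The functions $c\,U_a1$ give
equality. Conversely, a nonzero function that gives equality is extremal, and
Lemma~\ref{lem-2-6}, which includes both endpoints, shows that it has this form.
\qed

\subsection{Proof of Corollary~\ref{cor-2}}

We have $0\le u\le1$ and $c_\alpha\int u\,d\tau=1$. If $\rho$ is the projection
onto a unit vector $f$, then $u(z)=|f(z)|^2(1-|z|^2)^\alpha$. In this case,
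Theorem~\ref{th-1} gives, for every $r>1$,
\[
c_{r\alpha}\int u^r\,d\tau=\|f\|_{2r,r\alpha}^{2r}\le1 .
\]
By convexity, the bound $c_{r\alpha}\int u^r\,d\tau\le1$ holds for all states.
Therefore,
\[
c_\alpha\int\frac{u-u^r}{r-1}\,d\tau\ge\frac{1-c_\alpha/c_{r\alpha}}{r-1},
\]
with equality when $\rho$ is the projection onto some $k_a$. As $r\downarrow1$,
the integrand increases to $-u\log u$, and the right-hand side tends to
\[
\alpha\frac{d}{d\alpha}\log c_\alpha=\sum_{j=1}^n\frac{\alpha}{\alpha-j}.
\]
The monotone convergence theorem completes the proof.
\qed

\section{Grassmannians}

\subsection{Restriction to a hyperplane}

Until Subsection~\ref{sub-final}, we assume that $n>k$ and fix a unit vector
$\xi\in\mathcal V$. For an $n\times n$ matrix $A$, set
\[
\pi(A):=\bigl(\textstyle\bigwedge^kA\bigr)^{\otimes N}.
\]
Then $\pi(AB)=\pi(A)\pi(B)$ and $\pi(A^*)=\pi(A)^*$. For a unit vector
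$z\in\mathbb C^n$ and a scalar $\theta$, we have
\begin{equation}\label{eq-nz}
\textstyle\bigwedge^k(I-\theta zz^*)=I-\theta\,\Pi_z,
\end{equation}
where $\Pi_z$ is the orthogonal projection onto
$z\wedge\bigwedge^{k-1}\mathbb C^n$. Define
\[
h(\theta,z):=\langle\pi(I-\theta zz^*)\xi,\xi\rangle,
\qquad 0\le\theta\le1,\quad |z|=1 .
\]
This is a polynomial in $\theta$. By \eqref{eq-nz}, it satisfies $0\le h\le1$ and
$h(0,z)=1$, and it is positive for $\theta<1$.

Let $P_W$ be the orthogonal projection onto $W$ and set $S_W(z):=|P_Wz|^2$. If
$\xi=e_W$, then
\begin{equation}\label{eq-coherent}
h(\theta,z)=\det\bigl(P_W(I-\theta zz^*)|_W\bigr)^N=(1-\theta S_W(z))^N .
\end{equation}

Let $\mathbb E$ denote the average over the unit sphere of $\mathbb C^n$. Let
$\Delta$ be one quarter of the Laplace--Beltrami operator on this sphere, and set
$\Gamma(g):=\frac14|\nabla g|^2$, where $\nabla$ is the spherical gradient.
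Finally, put
\[
D:=\theta\partial_\theta,\qquad L_M:=D(D+n-1)-\theta(D+k)(D-M).
\]
In expanded form,
\begin{equation}\label{eq-L}
L_M=(1-\theta)D^2+(n-1-k\theta)D+M\theta(D+k).
\end{equation}

\begin{lemma}\label{lem-3-1}
For every integer $M\ge0$ and every $W$, one has
\[
(\Delta+L_M)(1-\theta S_W)^M=0 .
\]
Moreover, $(\Delta+L_N)h=0$.
\end{lemma}

\begin{proof}
Write $S:=S_W$. This is the restriction of a quadratic form to the sphere, and a
direct computation gives
\[
\Gamma(S)=S(1-S),\qquad\Delta S=k-nS .
\]
Let $\sigma:=(1-\theta S)^M$. On functions of the product $\theta S$, the
operators $S\partial_S$ and $D$ coincide. Also,
$\partial_S\sigma=\theta(D-M)\sigma$. Therefore,
\begin{align*}
\Delta\sigma
&=(S\partial_S+k)\partial_S\sigma-\bigl(S^2\partial_S^2+nS\partial_S\bigr)\sigma\\
&=\theta(D+k)(D-M)\sigma-D(D+n-1)\sigma=-L_M\sigma .
\end{align*}

For the second assertion, we show that the projections $e_We_W^*$ span all
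operators on $\mathcal V$. For an $n\times k$ matrix $Z$ with columns
$Z_1,\ldots,Z_k$, set $e(Z):=(Z_1\wedge\cdots\wedge Z_k)^{\otimes N}$. Suppose
that an operator $T$ on $\mathcal V$ satisfies $\langle Te_W,e_W\rangle=0$ for all
$W$. Then $\langle Te(Z),e(Z')\rangle$ is a polynomial in $Z$ and
$\overline{Z'}$ that vanishes for $Z=Z'$. Hence it vanishes identically, and
$T=0$.

Thus $\xi\xi^*$ is a linear combination of the projections $e_We_W^*$. By
\eqref{eq-coherent}, the function $h$ is a linear combination of the functions
$(1-\theta S_W)^N$, and the first assertion applies.
\end{proof}

\subsection{Key lemmas}

Set
\[
\mathcal E:=-\Gamma(h)-(1-\theta)(Dh)^2-N\theta\,h\,Dh .
\]
This is a polynomial in $\theta$ that vanishes at $\theta=0$.

\begin{lemma}\label{lem-3-2}
One has $\mathcal E\ge0$ for $0\le\theta\le1$. For every integer $r\ge0$,
\begin{equation}\label{eq-power}
(\Delta+L_{rN})h^r=-r(r-1)h^{r-2}\mathcal E,
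\end{equation}
where the right-hand side is zero for $r=0,1$.
\end{lemma}

\begin{proof}
The identity is trivial for $r=0$ and is Lemma~\ref{lem-3-1} for $r=1$. For
$r\ge2$, the chain rule, \eqref{eq-L}, and Lemma~\ref{lem-3-1} give
\[
(\Delta+L_N)h^r
=r(r-1)h^{r-2}\bigl(\Gamma(h)+(1-\theta)(Dh)^2\bigr)-(r-1)Nk\theta h^r .
\]
On the other hand,
\[
(L_{rN}-L_N)h^r=(r-1)N\theta\bigl(rh^{r-1}Dh+kh^r\bigr).
\]
Adding these identities, we get \eqref{eq-power}.

It remains to determine the sign of $\mathcal E$. By continuity, we may assume
that $\theta<1$. Fix $z$ and set
\[
A:=(I-\theta zz^*)^{1/2},\qquad\psi:=h^{-1/2}\pi(A)\xi .
\]
Then $\psi$ is a unit vector. Define a matrix $\gamma$ by
\[
\frac{d}{d\varepsilon}\langle\pi(I+\varepsilon B)\psi,\psi\rangle\Big|_{\varepsilon=0}
=N\operatorname{tr}(\gamma B)\quad\text{for all matrices }B .
\]
If $B=ww^*$ with $|w|=1$, then \eqref{eq-nz} shows that the derivative of
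$\pi(I+\varepsilon B)$ at zero is a sum of $N$ orthogonal projections. Hence
$0\le\langle\gamma w,w\rangle\le1$, that is,
\begin{equation}\label{eq-pauli}
0\le\gamma\le I .
\end{equation}
Since $\pi$ is multiplicative, a first-order variation $H$ of the matrix
$I-\theta zz^*$ changes $h$ by
\[
Nh\operatorname{tr}\bigl(\gamma A^{-1}HA^{-1}\bigr).
\]

Let $x:=\langle\gamma z,z\rangle$. Taking $H=-zz^*$, we obtain
\[
Dh=-\frac{N\theta}{1-\theta}\,hx .
\]
Next, let $w$ be a unit vector with $\langle w,z\rangle=0$. Moving $z$ along the
sphere in the direction $w$ corresponds to $H=-\theta(wz^*+zw^*)$. The derivative
of $h$ in this direction is therefore
\[
-\frac{2N\theta}{\sqrt{1-\theta}}\,h\operatorname{Re}\langle\gamma z,w\rangle .
\]
The derivative in the direction $iz$ is zero. Consequently,
\[
\Gamma(h)=\frac{N^2\theta^2h^2}{1-\theta}\bigl(|\gamma z|^2-x^2\bigr).
\]
Substituting these formulas into the definition of $\mathcal E$ gives
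\[
\mathcal E=\frac{N^2\theta^2h^2}{1-\theta}\,\bigl\langle(\gamma-\gamma^2)z,z\bigr\rangle ,
\]
which is nonnegative by \eqref{eq-pauli}.
\end{proof}

The next lemma inverts $L_M$. Its point is that the kernel is a positive mixture
of the functions $s^M$, with a weight that does not depend on $M$. For
$\theta,s\in[0,1]$, set
\[
\omega(\theta,s):=s^{n-k-1}\sum_{j=0}^{k-1}\binom{k-1}{j}\frac{(n-k)_j}{j!}
(1-s)^j(1-\theta)^j\theta^{k-1-j}\ge0 .
\]

\begin{lemma}\label{lem-3-3}
Let $M\ge0$ and let $F$ be a polynomial with $F(0)=0$. Then
\[
F(1)=\int_0^1\int_0^1\omega(\theta,s)\,s^M\,\frac{L_MF(\theta)}{\theta}\,ds\,d\theta .
\]
\end{lemma}

\begin{proof}
Let $c:=n-k+M>0$. We have
\[
\theta^{-1}L_MF=PF''+QF'+kMF,
\]
where $P:=\theta(1-\theta)$ and $Q:=n-(k-M+1)\theta$. The adjoint equation
$(PK)''-(QK)'+kMK=0$ reads
\[
\theta(1-\theta)K''+\bigl(2-n-(3-k+M)\theta\bigr)K'+(k-1)(M+1)K=0 .
\]
In the variable $1-\theta$, this is the hypergeometric equation with parameters
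$(1-k,\,M+1;\,c+1)$. It therefore has the polynomial solution
\[
K(\theta):=\frac1c\,{}_2F_1(1-k,M+1;c+1;1-\theta),\qquad K(1)=\frac1c .
\]
Pfaff's identity
\[
{}_2F_1(a,b;d;y)=(1-y)^{-a}\,{}_2F_1\Bigl(a,d-b;d;\frac{y}{y-1}\Bigr)
\]
gives
\[
K(\theta)=\sum_{j=0}^{k-1}\binom{k-1}{j}\frac{(n-k)_j}{(c)_{j+1}}(1-\theta)^j\theta^{k-1-j}.
\]
Since
\[
\frac1{(c)_{j+1}}=\frac1{j!}\int_0^1s^{c-1}(1-s)^j\,ds,
\]
we conclude that $K(\theta)=\int_0^1\omega(\theta,s)s^M\,ds$.

Finally, integrating by parts twice, we obtain
\begin{align*}
\int_0^1K\,\frac{L_MF}{\theta}\,d\theta
&=\Bigl[P(KF'-K'F)+(Q-P')KF\Bigr]_0^1\\
&=cK(1)F(1)-(n-1)K(0)F(0)=F(1).
\end{align*}
This proves the formula.
\end{proof}

\begin{lemma}\label{lem-3-4}
For every continuous convex function $\Phi\colon[0,1]\to\mathbb R$, one has
\[
\mathbb E\,\Phi\bigl(h(1,z)\bigr)\le\mathbb E\,\Phi\bigl((1-S_{W_0}(z))^N\bigr).
\]
\end{lemma}

\begin{proof}
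For an integer $r\ge0$, consider the polynomial
\[
F(\theta):=\mathbb E\,(1-\theta S_{W_0})^{rN}-\mathbb E\,h(\theta,z)^r .
\]
Then $F(0)=0$. The Laplacian of a smooth function on the sphere has mean zero.
Hence Lemmas~\ref{lem-3-1} and~\ref{lem-3-2} give
\[
L_{rN}F=r(r-1)\,\mathbb E\bigl[h^{r-2}\mathcal E\bigr].
\]
We apply Lemma~\ref{lem-3-3} with $M=rN$. Writing $s^{rN}=s^{2N}(s^N)^{r-2}$, we
obtain, for $\Phi(y)=y^r$,
\begin{multline}\label{eq-deficit}
\mathbb E\,\Phi\bigl((1-S_{W_0})^N\bigr)-\mathbb E\,\Phi\bigl(h(1,z)\bigr)\\
=\int_0^1\int_0^1\omega(\theta,s)\,s^{2N}\,
\mathbb E\Bigl[\Phi''\bigl(s^Nh(\theta,z)\bigr)\frac{\mathcal E(\theta,z)}{\theta}\Bigr]\,ds\,d\theta .
\end{multline}
By linearity, \eqref{eq-deficit} holds for every polynomial $\Phi$. If $\Phi$ is
convex on $[0,1]$, the right-hand side is nonnegative by Lemma~\ref{lem-3-2}. A
continuous convex function is the uniform limit of its Bernstein polynomials,
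which are convex. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{th-2}}\label{sub-final}

By convexity, it is enough to prove the inequality for $\rho=\xi\xi^*$, where
$\xi$ is a unit vector. In this case we write $u_\xi$ for $u_\rho$. We fix $k$ and
$N$ and use induction on $n$. For $n=k$, the space $\mathcal V$ is
one-dimensional and there is nothing to prove.

Let $n>k$. A uniformly distributed $W\in\mathrm{Gr}(k,n)$ can be obtained by first
choosing a uniform unit vector $z$ and then choosing a uniform $k$-dimensional
subspace of $z^\perp$. Set
\[
\xi_z:=\pi(I-zz^*)\xi .
\]
The operator $\pi(I-zz^*)$ is an orthogonal projection. It maps each coherent
vector to a multiple of a coherent vector of $z^\perp$, and it fixes $e_W$ when
$W\subset z^\perp$. Hence $\xi_z\in\mathcal V(z^\perp)$, $|\xi_z|^2=h(1,z)$, and
\[
u_\xi(W)=|\langle\xi_z,e_W\rangle|^2\quad\text{for }W\subset z^\perp .
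\]

Let $u_0'$ be the Husimi density of a coherent state on $\mathrm{Gr}(k,n-1)$, and
define
\[
\Psi(y):=\int_{\mathrm{Gr}(k,n-1)}\Phi\bigl(y\,u_0'(W)\bigr)\,dW,\qquad 0\le y\le1 .
\]
This function is continuous and convex. If $\xi_z\ne0$, we apply the induction
hypothesis in $z^\perp$ to the vector $\xi_z/|\xi_z|$ and the convex function
$y\mapsto\Phi(h(1,z)y)$. It shows that the average of $\Phi(u_\xi(W))$ over
$W\subset z^\perp$ is at most $\Psi(h(1,z))$. The same bound is trivial if
$\xi_z=0$. If $\xi$ is coherent, then $\xi_z$ is a multiple of a coherent vector,
and the bound is an equality.

Averaging over $z$ and applying Lemma~\ref{lem-3-4} to $\Psi$, we get
\[
\int\Phi(u_\xi)\,dW
\le\mathbb E\,\Psi\bigl(h(1,z)\bigr)
\le\mathbb E\,\Psi\bigl((1-S_{W_0})^N\bigr)
=\int\Phi(u_0)\,dW .
\]
The last equality uses \eqref{eq-coherent}. This completes the induction.

\medskip

We turn to the case of equality. Let $\rho$ be any state. The inequality with
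$\Phi(y)=\pm y$ shows that $u_\rho$ and $u_0$ have the same mean. It also shows
that the continuous function
\[
\eta(\lambda):=\int(u_0-\lambda)_+\,dW-\int(u_\rho-\lambda)_+\,dW
\]
is nonnegative. Up to an affine function, a continuous convex $\Phi$ equals
\[
y\mapsto\int_{(0,1)}\bigl((y-\lambda)_+-y(1-\lambda)\bigr)\,\Phi''(d\lambda).
\]
The integrand is nonpositive, so Tonelli's theorem gives
\[
\int\Phi(u_0)\,dW-\int\Phi(u_\rho)\,dW=\int_{(0,1)}\eta(\lambda)\,\Phi''(d\lambda).
\]
If $\Phi$ is strictly convex, the measure $\Phi''$ charges every interval, and
equality implies $\eta\equiv0$. Since $\max u_0=1$, it follows that
$\int(u_\rho-\lambda)_+\,dW>0$ for every $\lambda<1$. By compactness,
$\langle\rho e_W,e_W\rangle=1$ for some $W$. Hence $\rho=e_We_W^*$.
\qed

\subsection{Proof of Corollary~\ref{cor-3}}

Let $m$ be the common measure of $E$ and $E^*$. Applying Theorem~\ref{th-2} with
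$\Phi(y)=(y-\lambda)_+$, we obtain
\[
\int_Eu_\rho\,dW
\le\int(u_\rho-\lambda)_+\,dW+\lambda m
\le\int(u_0-\lambda)_+\,dW+\lambda m
=\int_{E^*}u_0\,dW .
\]
This is the required inequality.
\qed

\begin{thebibliography}{99}

\bibitem{BBHOP}
F.~Bayart, O.~F.~Brevig, A.~Haimi, J.~Ortega-Cerd\`a, K.-M.~Perfekt,
\emph{Contractive inequalities for Bergman spaces and multiplicative Hankel forms},
Trans. Amer. Math. Soc. 371 (2019).

\bibitem{BOSZ}
O.~F.~Brevig, J.~Ortega-Cerd\`a, K.~Seip, J.~Zhao,
\emph{Contractive inequalities for Hardy spaces},
Funct. Approx. Comment. Math. 59 (2018).

\bibitem{BL}
H.~Brezis, E.~H.~Lieb,
\emph{A relation between pointwise convergence of functions and convergence of functionals},
Proc. Amer. Math. Soc. 88 (1983).

\bibitem{Burbea}
J.~Burbea,
\emph{Sharp inequalities for holomorphic functions},
Illinois J. Math. 31 (1987).

\bibitem{Frank}
R.~L.~Frank,
\emph{Sharp inequalities for coherent states and their optimizers},
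Adv. Nonlinear Stud. 23 (2023).

\bibitem{FL}
R.~L.~Frank, E.~H.~Lieb,
\emph{Sharp constants in several inequalities on the Heisenberg group},
Ann. of Math. (2) 176 (2012).

\bibitem{vHZ}
R.~van Haastrecht, G.~Zhang,
\emph{Wehrl inequalities for matrix coefficients of holomorphic discrete series},
preprint, 2024.

\bibitem{Hersch}
J.~Hersch,
\emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes},
C. R. Acad. Sci. Paris S\'er. A--B 270 (1970).

\bibitem{Kosov}
E.~Kosov,
\emph{Dimension-free Markov--Bernstein inequalities for product measures},
arXiv:2606.13575.

\bibitem{Kulikov}
A.~Kulikov,
\emph{Functionals with extrema at reproducing kernels},
Geom. Funct. Anal. 32 (2022).

\bibitem{LiSu}
X.~Li, G.~Su,
\emph{Contraction property on complex hyperbolic ball},
preprint, 2024.

\bibitem{Lieb}
E.~H.~Lieb,
\emph{Proof of an entropy conjecture of Wehrl},
Comm. Math. Phys. 62 (1978).

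\bibitem{LS14}
E.~H.~Lieb, J.~P.~Solovej,
\emph{Proof of an entropy conjecture for Bloch coherent spin states and its generalizations},
Acta Math. 212 (2014).

\bibitem{LS16}
E.~H.~Lieb, J.~P.~Solovej,
\emph{Proof of the Wehrl-type entropy conjecture for symmetric $SU(N)$ coherent states},
Comm. Math. Phys. 348 (2016).

\bibitem{LS21}
E.~H.~Lieb, J.~P.~Solovej,
\emph{Wehrl-type coherent state entropy inequalities for $SU(1,1)$ and its $AX+B$ subgroup},
in: Partial Differential Equations, Spectral Theory, and Mathematical Physics, EMS Press, 2021.

\bibitem{Llinares}
A.~Llinares,
\emph{Contractive inequalities between Dirichlet and Hardy spaces},
Rev. Mat. Iberoam. 40 (2024).

\bibitem{NT}
F.~Nicola, P.~Tilli,
\emph{The Faber--Krahn inequality for the short-time Fourier transform},
Invent. Math. 230 (2022).

\bibitem{Sugita}
A.~Sugita,
\emph{Proof of the generalized Lieb--Wehrl conjecture for integer indices larger than one},
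J. Phys. A 35 (2002).

\bibitem{Zhu}
K.~Zhu,
\emph{Spaces of Holomorphic Functions in the Unit Ball},
Graduate Texts in Mathematics 226, Springer, 2005.

\end{thebibliography}

\end{document}
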